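\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title[Cyclic quadrilaterals in Lagrangian submanifolds]{Cyclic Quadrilaterals Inscribed in\\ a Closed Lagrangian Submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth Jordan curve is a closed Lagrangian submanifold of $\C$, and by a theorem of Greene and Lobb it inscribes every cyclic quadrilateral. We solve this peg problem in all dimensions: every closed Lagrangian submanifold $L$ of $\C^n$ contains, in some complex line, the vertices of a similar copy of any given cyclic quadrilateral. Nothing is assumed about the topology, the Maslov class or the Floer homology of $L$. The proof uses center-chord coordinates and the separation of the configurations ``on shell'' from those ``off shell''. If a quadrilateral were missing, the on-shell configurations would define a renormalization of $L$ by symplectic reduction, and its iterates would violate an energy inequality for holomorphic strips.
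\end{abstract}

\maketitle

\section{Introduction}

A cyclic quadrilateral is a set of four distinct points on a circle. After a similarity we may write it as $Q=\{\zeta_1,\zeta_2,\zeta_3,\zeta_4\}\subset\C$, with $|\zeta_k|=1$. We say that a set $L\subset\C^n$ \emph{inscribes} $Q$ if there are $x,y\in\C^n$ such that
\begin{equation}\label{eq:peg}
y\neq0,\qquad x+\zeta_k\,y\in L,\quad k=1,2,3,4.
\end{equation}
These four points are the vertices of a similar copy of $Q$ lying in a complex line.

For $n=1$ and $L$ a Jordan curve, deciding whether \eqref{eq:peg} has a solution is the classical peg problem, which Toeplitz posed for squares in 1911 (see the survey \cite{Mat}). After work of Vaughan \cite{Mey} and Hugelmeyer \cite{Hug}, Greene and Lobb proved that a smooth Jordan curve inscribes every rectangle \cite{GL1} and, in fact, every cyclic quadrilateral \cite{GL2}. Much of the subsequent work has lowered the regularity of the curve, for rectangles and isosceles trapezoids (\cite{GL3}, \cite{AI1}, \cite{AI2}, \cite{LP}, \cite{Bar}). The question for arbitrary continuous curves is not addressed here.

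A smooth Jordan curve is the same thing as a closed connected Lagrangian submanifold of $\C$. Moreover, for any $n$-dimensional $L\subset\C^n$, condition \eqref{eq:peg} consists of $4n$ equations in $4n$ unknowns. So the peg problem makes sense in every dimension: \emph{does every closed Lagrangian submanifold of $\C^n$ inscribe every cyclic quadrilateral?} As far as we know, this was unanswered for each $n\geq2$, even for squares. The known arguments rest on special features of the torus $L\times L\subset\C^2$. Those of \cite{GL1} and \cite{GL2} turn a counterexample into a Lagrangian Klein bottle, or a Lagrangian torus of minimal Maslov number $4$, neither of which exists in $\C^2$. Those of \cite{GL3} and \cite{AI1} use Floer homology or a sheaf quantization. For a general $L$ no comparable topological restriction is available, and Floer homology need not be defined.

We borrow coordinates and terminology from the work of Craizer, Domitrz and Rios \cite{CDR} on the improper affine sphere (IAS) obtained from a single Lagrangian submanifold $L$. They describe a pair of points of $L$ by its center $x$ and its half-chord $y$. They then separate the pairs near $y=0$, said to be \emph{on shell}, from the remaining ones, and treat the on-shell part as a Lagrangian object of its own, presented by reduction from a big phase space. A similar separation, for triples of points, appears in our proof of the following result.

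\begin{theorem}\label{main}
Every closed Lagrangian submanifold of $\C^n$, $n\geq1$, of class $C^1$, inscribes every cyclic quadrilateral.
\end{theorem}

The statement fails for every quadrilateral that is not cyclic, and it fails without compactness, cf. Example \ref{ex:torus}. For $n=1$ it is the theorem of \cite{GL2}, of which we obtain a different proof. For rectangles, it can be read as a global property of the IAS.

\begin{corollary}\label{cor:ias}
For every $\theta\in(0,\pi)$, the center-chord IAS of a smooth closed Lagrangian submanifold has two points over the same center whose half-chords are $y$ and $e^{i\theta}y$, with $y\neq0$.
\end{corollary}

The proof is by contradiction. Take three vertices of a copy of $Q$ on $L$, $rL$ and $L$, with $r$ close to $1$, and follow the fourth vertex. The on-shell triangles make it trace a rescaled copy of $L$. If $L$ does not inscribe $Q$, the off-shell triangles stay away from this copy, and their contribution can be removed. The operation can then be iterated. For $r>1$, it presents $L$ as a reduction of closed Lagrangian submanifolds that bound only very large holomorphic discs. For $r<1$, it makes the energy needed to destroy such a presentation very small. Theorem \ref{lower} below shows that these two conclusions are incompatible.

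Several ingredients have a history. The locus of the fourth vertex and its area identity were used by Tao \cite{Tao}. The weighted symplectic forms, and the nondegeneracy of the constant configurations, appear in \cite{GL2}. The circle factor of Proposition \ref{cut} plays a role similar to Guillermou's doubling of sheaves \cite{Gui}. Section \ref{sec:floer} uses Floer theory below the bubbling threshold, as in Chekanov \cite{Che} and Oh \cite{Oh1}, together with Fukaya's trick \cite{Fuk}. Moving actions by locally constant Hamiltonians is a device familiar from the study of barcodes, cf. \cite{CGG}. What we believe to be new is the renormalization and its use in two opposite directions.

The remaining sections are arranged as follows.

In section 2, we recall the center-chord construction and extend its coordinates to cyclic quadrilaterals. In section 3, we describe the triangles on shell and the Lagrangian submanifold traced by their fourth vertex.

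In section 4, we introduce closed generating Lagrangians and their two energies, show how to remove unwanted parts of a reduction, and state Theorem \ref{lower}. Then, in section 5, we construct the renormalization and deduce Theorem \ref{main}.

Section 6, the only one in which Floer's equation appears, contains the proof of Theorem \ref{lower}.

\section{Center-chord coordinates and inscribed quadrilaterals}

\begin{notation}
On $\C^n$ we use the symplectic form $\omega(\xi,\eta)=\operatorname{Im}\sum\bar\xi_j\eta_j$ and its primitive $\lambda_z=\frac12\omega(z,\cdot)$. The Hamiltonian field of a function $H$ is $X_H=i\nabla H$, with flow $\phi_H^\tau$. Submanifolds are embedded, and \emph{closed} means nonempty, compact and without boundary. Until subsection \ref{sec:C1}, $L\subset\C^n$ is a smooth closed Lagrangian submanifold.
\end{notation}

\subsection{Center-chord IAS and rectangles}

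The chords of $L$ form the manifold
$$
\mathcal L=\{(x,y)\in\C^n\times\C^n :\ x+y\in L,\ x-y\in L\}.
$$
The form $\omega(dx,y)$ is closed on $\mathcal L$. If $f$ is a local primitive, then $(x,f)$ parametrizes the center-chord IAS of $L$, and $y$ is the symplectic gradient of $f$ at the regular points \cite{CDR}. The involution $y\mapsto-y$ preserves $\mathcal L$. Its fixed set $\{y=0\}$ is a copy of $L$, and the germ of $\mathcal L$ along this set is the on-shell part.

For $Q=\{\pm1,\pm e^{i\theta}\}$, condition \eqref{eq:peg} says that $(x,y)$ and $(x,e^{i\theta}y)$ both belong to $\mathcal L$, with $y\neq0$. Hence Corollary \ref{cor:ias} is the rectangular case of Theorem \ref{main}.

\subsection{Cyclic quadrilaterals}

For a general $Q$ we keep the coordinates $(x,y)$, now the center and a half-diameter of the circumscribed circle, and we write
$$
z_k=x+\zeta_k\,y,\qquad k=1,2,3,4.
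$$
Choose real numbers $a_k$, not all zero, with $\sum a_k=0$ and $\sum a_k\zeta_k=0$. No three of the $\zeta_k$ are collinear, so every $a_k$ is nonzero.

\begin{notation}\label{labels}
Any of the four points may be labelled $\zeta_4$. Once it is chosen, we set $c_k=-a_k/a_4$ for $k=1,2,3$, so that
\begin{equation}\label{eq:c}
c_1+c_2+c_3=1,\qquad c_1\zeta_1+c_2\zeta_2+c_3\zeta_3=\zeta_4 .
\end{equation}
Since $\zeta_4$ is not in the convex hull of the other three points, some $c_k$ is negative. We always label the points so that $c_2<0$.
\end{notation}

Let $E=(\C^n)^3$, with the symplectic form $\Omega=c_1\omega\oplus c_2\omega\oplus c_3\omega$. Let $W\subset E$ be the image of the injective linear map $(x,y)\mapsto(z_1,z_2,z_3)$. We call the elements of $W$ \emph{triangles}, and we call $z_4:W\to\C^n$ the \emph{fourth vertex}.

\begin{proposition}\label{linear}
On $W$ we have
\begin{equation}\label{eq:area}
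z_4^*\lambda=c_1z_1^*\lambda+c_2z_2^*\lambda+c_3z_3^*\lambda .
\end{equation}
Moreover, there is a linear symplectomorphism $(E,\Omega)\to\C^n\times\C^{2n}$ which takes $W$ onto $\C^n\times\R^{2n}$ and turns $z_4$ into the projection on $\C^n$.
\end{proposition}

\begin{proof}
Expand $\sum_{k=1}^4a_k\,\omega(x+\zeta_ky,\,x'+\zeta_ky')$. The coefficients that occur are $\sum a_k$, $\sum a_k\zeta_k$, $\sum a_k\bar\zeta_k$ and $\sum a_k|\zeta_k|^2$. All of them vanish, the last one because $|\zeta_k|=1$. This gives \eqref{eq:area}, and also $\Omega|_W=z_4^*\omega$.

As $z_4$ is onto, the kernel of $\Omega|_W$ is $\ker z_4$. Its real dimension is $2n$, which is the codimension of $W$. So $W$ is coisotropic and $z_4$ is its reduction map. The second assertion is the normal form of a coisotropic subspace.
\end{proof}

\begin{lemma}\label{real}
If a Lagrangian subspace of $\C^n$ contains $(\zeta_1-\zeta_2)y$ and $(\zeta_1-\zeta_3)y$, then $y=0$.
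\end{lemma}

\begin{proof}
The two vectors are $\eta$ and $\mu\eta$, with $\mu\notin\R$. Then $0=\omega(\eta,\mu\eta)=|\eta|^2\operatorname{Im}\mu$.
\end{proof}

\begin{example}\label{ex:torus}
Let $L=\{|z^1|=\dots=|z^n|=1\}$, and let $\zeta_1,\dots,\zeta_4$ be arbitrary distinct points of $\C$. If \eqref{eq:peg} holds and the coordinate $y^j$ is nonzero, then the $\zeta_k$ lie on the circle $|x^j+\zeta y^j|=1$. So this torus inscribes only cyclic quadrilaterals. By Lemma \ref{real}, the noncompact Lagrangian submanifold $\R^n$ inscribes none.
\end{example}

\section{Description of the triangles on shell}

For $r>0$ close to $1$, we put
\begin{equation}\label{eq:rho}
\T_r=(L\times rL\times L)\cap W,\qquad \rho=\rho(r)=\sqrt{1+c_2(r^2-1)} .
\end{equation}
Since $c_2<0$, we have $\rho<1$ for $r>1$, and $\rho>1$ for $r<1$.

The set $\T_1$ contains the constant triangles, those with $y=0$. The next proposition follows them as $r$ varies.

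\begin{proposition}\label{onshell}
Assume that $L$ does not inscribe $Q$. For $r$ close enough to $1$, the set $\T_r$ is the disjoint union of two compact sets $\T_r^s$ and $\T_r^o$ with the following properties:
\begin{enumerate}
\item $L\times rL\times L$ is transversal to $W$ along $\T_r^s$, and $z_4$ maps $\T_r^s$ diffeomorphically onto a closed Lagrangian submanifold $L^s_r\subset\C^n$.
\item $z_4(\T_r^o)$ does not meet $L^s_r$.
\item Some compactly supported Hamiltonian diffeomorphism of $\C^n$ takes $L^s_r$ to $\rho L$.
\end{enumerate}
\end{proposition}

\begin{proof}
We identify $\T_r$ with the zero set of the map
$$
F_r:L^3\to E/W,\qquad F_r(p_1,p_2,p_3)=(p_1,rp_2,p_3)+W .
$$
The diagonal $\Delta\subset L^3$ consists of zeros of $F_1$. By Lemma \ref{real}, the kernel of $dF_1$ at a point of $\Delta$ is the tangent space of $\Delta$. Since $\dim E/W=2n$, the map $F_1$ is a submersion along $\Delta$.

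By the implicit function theorem and compactness, $\Delta$ has an open neighborhood $O$ with the following property. For $r$ near $1$, the zeros of $F_r$ in $\overline O$ are regular, lie in $O$, and form the image of an embedding $\iota_r:L\to L^3$. Here $\iota_r$ depends smoothly on $r$, and $\iota_1$ is the diagonal embedding. Let $\T_r^s$ be the corresponding set of triangles, and let $\T_r^o=\T_r\setminus\T_r^s$. Both sets are compact.

Let $j_r:L\to\C^n$ be the fourth vertex of the triangle given by $\iota_r$. The map $j_1$ is the inclusion, so $j_r$ is an embedding for $r$ near $1$. Each component of $\iota_r$ is homotopic to the identity of $L$. By \eqref{eq:area}, the form $j_r^*\lambda$ is therefore closed, and its class is
$$
[j_r^*\lambda]=(c_1+c_2r^2+c_3)\,[\lambda|_L]=\rho^2\,[\lambda|_L] .
$$
This proves (1), with $L^s_r=j_r(L)$. It also shows that $\rho(r)^{-1}j_r$ is a Lagrangian isotopy of $L$ with constant Liouville class. Such an isotopy is exact, so its images are carried by a compactly supported Hamiltonian isotopy of $\C^n$. This proves (3).

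The triangles in $\T_1^o$ have $y\neq0$. As $L$ does not inscribe $Q$, the compact set $z_4(\T_1^o)$ does not meet $L=L^s_1$. Since $L^3\setminus O$ is compact, (2) persists for $r$ near $1$.
\end{proof}

\begin{example}
Let $L$ be the unit circle in $\C$. The nonconstant triangles of $\T_1$ are given by $x=0$, $|y|=1$, and their fourth vertices sweep $L$ itself. So the hypothesis on $L$ is needed for (2). This is the only point of the paper where that hypothesis is used directly.
\end{example}

\section{Closed generating Lagrangians and their energies}

\subsection{Areas of discs and displacement energy}

Let $N\subset\C^M$ be a closed Lagrangian submanifold. Let $\hbar_0(N)$ be the infimum of the areas of the nonconstant holomorphic discs with boundary on $N$, and define
$$
\hbar(N)=\sup\{\hbar_0(\Psi(N)) :\ \Psi \text{ a symplectomorphism of }\C^M\}.
$$
Every symplectomorphism of $\C^M$ agrees near $N$ with a compactly supported Hamiltonian diffeomorphism, so it suffices to use those. We have $0<\hbar(N)<\infty$. Indeed, $\hbar_0(N)$ is positive by Gromov's compactness theorem \cite{Gro}, and it is at most the energy needed to displace $N$ from itself \cite{Che}.

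The number $\hbar$ is invariant under symplectomorphisms and under complex conjugation. The components of a holomorphic disc in a product are holomorphic discs, so
\begin{equation}\label{eq:hbar}
\hbar(rN)=r^2\hbar(N),\qquad \hbar(N_1\times N_2)\geq\min\{\hbar(N_1),\hbar(N_2)\}.
\end{equation}
A round circle of radius $R$ in $\C$ has $\hbar\geq\pi R^2$.

The Hofer norm $\|\phi\|$ of a compactly supported Hamiltonian diffeomorphism is the infimum of $\int_0^1(\max G_s-\min G_s)\,ds$ over the compactly supported Hamiltonians $G_s$ that generate $\phi$. For a closed subset $Y\subset\C^M$, we define
$$
e(N,Y)=\inf\{\|\phi\| :\ \phi(N)\cap Y=\emptyset\}\in[0,\infty].
$$
This number is unchanged when a symplectomorphism is applied to both $N$ and $Y$. It is multiplied by $r^2$ when both are dilated by $r$.

\begin{remark}\label{cutoff}
In estimating $e(N,Y)$ we may also use the pull-back of a compactly supported Hamiltonian on one factor of a product, or a symplectic conjugate of such a pull-back. Indeed, multiply it by a compactly supported function with values in $[0,1]$ that equals $1$ near the trajectories of $N$. This does not change the motion of $N$, and it does not increase the oscillation.
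\end{remark}

\subsection{Generating Lagrangians}

As in \cite[Section 4.2]{CDR} and \cite[Section 19]{AGV}, we present Lagrangian submanifolds of $\C^n$ by reduction. The \emph{big phase space} is $\C^n\times\C^m$, with $m\geq0$ arbitrary. The \emph{mixed space} is $A=\C^n\times\R^m$, and $\pi:A\to\C^n$ is the projection. Instead of the graph of the differential of a generating family, we use a closed Lagrangian submanifold $N$ of the big phase space. We write
$$
\Sigma(N)=N\cap A,\qquad X(N)=\pi(\Sigma(N)),\qquad e(N)=e(N,A).
$$

\begin{definition}\label{gen}
We say that $N$ \emph{generates} $L$ if
\begin{enumerate}
\item the set $\Sigma_L=\Sigma(N)\cap\pi^{-1}(L)$ is open in $\Sigma(N)$,
\item $N$ is transversal to $A$ along $\Sigma_L$, and
\item $\pi:\Sigma_L\to L$ is a diffeomorphism.
\end{enumerate}
The set $Z=X(N)\setminus L$, which is then compact, is called the \emph{residue} of $N$.
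\end{definition}

For instance, $L$ generates itself, with $m=0$ and empty residue. If $N$ generates $L$, then $rN$ generates $rL$. If $\varphi$ is a symplectomorphism of $\C^n$, then $(\varphi\times\mathrm{id})(N)$ generates $\varphi(L)$ and has the same $\hbar$ and $e$ as $N$.

\subsection{Removal of the residue}

An arbitrary residue can be traded for a distant copy of $L$, at no cost in either energy.

\begin{proposition}\label{cut}
Suppose that $N$ generates $L$, and let $v\in\C^n$ satisfy $L\cap(L+v)=\emptyset$. Then there is $N'\subset\C^n\times\C^{m+1}$ which generates $L$, has residue $L+v$, and satisfies
$$
\hbar(N')\geq\hbar(N),\qquad e(N')\leq e(N).
$$
Suppose in addition that $\varphi$ is a compactly supported Hamiltonian diffeomorphism of $\C^n$ with $\varphi(X(N))\cap L=\emptyset$. Then we can also arrange that $e(N')\leq\|\varphi\|$.
\end{proposition}

\begin{proof}
Let $Z'$ be the residue of $N$, together with $\varphi(X(N))$ if $\varphi$ is given. This is a compact set disjoint from $L$. We make the following choices:
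\begin{itemize}
\item a compactly supported smooth function $\chi$ on $\C^n$, equal to $0$ near $L$ and to $1$ near $Z'$;
\item a smooth function $\psi$ on $\R$, equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[\frac12,\infty)$;
\item the linear function $\ell$ on $\C^n$ with $X_\ell=v$.
\end{itemize}
Take $R$ so large that
\begin{equation}\label{eq:R}
\pi R^2\geq\hbar(N),\qquad \max|\psi'|\cdot\max_{L\cup Z'}|\ell|<R^2/2 .
\end{equation}
Let $w=w_1+iw_2$ be the new coordinate, and let $S=\{|w|=R\}$. Let $g_1$ and $g_2$ be the time-one maps of the Hamiltonians
$$
3R\,\chi(z)\,w_1\qquad\text{and}\qquad\psi(w_1/R)\,\ell(z),\qquad z\in\C^n,
$$
whose flows are complete. We define
$$
g=g_2\circ g_1,\qquad N'=g(N\times S).
$$
By \eqref{eq:hbar} and \eqref{eq:R}, $\hbar(N')\geq\hbar(N)$.

The map $g$ does not change the $\C^m$-coordinates. For $z$ near $L\cup Z'$, where $\chi$ is locally constant, it acts on the other coordinates by
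\begin{equation}\label{eq:g}
(z,w_1,w_2)\mapsto\Big(z+\psi\big(\tfrac{w_1}{R}\big)v,\ \ w_1,\ \ w_2+3R\chi(z)+\tfrac1R\psi'\big(\tfrac{w_1}{R}\big)\ell(z)\Big).
\end{equation}
Let $z\in L\cup Z'$ and $w\in S$. The term containing $\psi'$ has absolute value less than $R/2$, and it vanishes unless $|w_1|<R/2$, in which case $|w_2|>R/2$. So the last coordinate in \eqref{eq:g} is positive if $z\in Z'$. If $z\in L$, it vanishes exactly for $w=\pm R$.

It follows that $\Sigma(N')$ consists of the set $\Sigma_L\times\{R\}$ and of the translate by $v$ of $\Sigma_L\times\{-R\}$. Near the first set $g$ is the identity, and $S$ is transversal to $\R$. Hence $N'$ generates $L$, with residue $L+v$.

Let $A'=A\times\R$ be the new mixed space. Suppose that $\phi(N)\cap A=\emptyset$. Since $g$ preserves the $\C^m$-coordinates, $g(\phi(N)\times S)$ does not meet $A'$. This set is the image of $N'$ under $g\circ(\phi\times\mathrm{id})\circ g^{-1}$. By Remark \ref{cutoff}, $e(N')\leq\|\phi\|$, and therefore $e(N')\leq e(N)$.

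Finally, take $\phi=\varphi\times\mathrm{id}$. The points of $\phi(N)\cap A$ have $z\in Z'$. By \eqref{eq:g}, the set $g(\phi(N)\times S)$ again misses $A'$. The same conjugation gives $e(N')\leq\|\varphi\|$.
\end{proof}

\begin{corollary}\label{bounded}
There is $E_0<\infty$, depending only on $L$, with the following property. For every $N$ generating $L$, there is $N'$ generating $L$ with $\hbar(N')\geq\hbar(N)$ and $e(N')\leq E_0$.
\end{corollary}

\begin{proof}
Fix a compactly supported Hamiltonian diffeomorphism $\varphi$ of $\C^n$ with $\varphi(L)\cap L=\emptyset$, and put $E_0=\|\varphi\|$. Choose $v$ so that $L+v$ misses both $L$ and the support of $\varphi$. A first application of Proposition \ref{cut} makes the residue equal to $L+v$. Then $\varphi(L\cup(L+v))$ misses $L$, and a second application gives the bound on $e$.
\end{proof}

The next theorem goes in the opposite direction. Its proof is postponed to section \ref{sec:floer}.

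\begin{theorem}\label{lower}
There is $\delta>0$, depending only on $L$, such that every $N$ which generates $L$ and has $\hbar(N)>2\delta$ satisfies $e(N)\geq\delta$.
\end{theorem}

It is essential that $\delta$ does not depend on the dimension of the big phase space.

\section{Realization of cyclic quadrilaterals on a Lagrangian submanifold}

\subsection{The renormalization}

\begin{proposition}\label{renorm}
Assume that $L$ does not inscribe $Q$. Fix a labelling as in Notation \ref{labels}, and a number $r$ as in Proposition \ref{onshell}. For every $N$ generating $L$, there is $N^*$ generating $L$ such that
\begin{equation}\label{eq:renorm}
\hbar(N^*)\geq\frac{\min\{|c_1|,\,r^2|c_2|,\,|c_3|\}}{\rho^2}\,\hbar(N),\qquad
e(N^*)\leq\frac{|c_1|}{\rho^2}\,e(N).
\end{equation}
\end{proposition}

\begin{proof}
Put $L_1=L_3=L$ and $L_2=rL$, and let $v\in\C^n$ be a long vector. Apply Proposition \ref{cut} to $N$, $rN$ and $N$. We obtain $N_k\subset\C^n\times\C^{m_k}$, $k=1,2,3$, generating $L_k$ with residue $L_k+v$, and such that
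$$
\hbar(N_1),\,\hbar(N_3)\geq\hbar(N),\qquad\hbar(N_2)\geq r^2\hbar(N),\qquad e(N_1)\leq e(N).
$$

Give $B=\prod_k(\C^n\times\C^{m_k})$ the symplectic form which is $c_k\omega$ on the $k$-th factor. This factor is identified with a standard symplectic space by multiplication by $\sqrt{|c_k|}$, followed by conjugation if $c_k<0$. The identification preserves $\R^{m_k}$. Let $m'=m_1+m_2+m_3$. By Proposition \ref{linear}, there is a linear symplectomorphism $B\to\C^n\times\C^{2n+m'}$ which takes $W\times\R^{m'}$ to the mixed space and turns $z_4$ into $\pi$. Let $\widetilde N$ be the image of $N_1\times N_2\times N_3$.

By \eqref{eq:hbar},
\begin{equation}\label{eq:tilde1}
\hbar(\widetilde N)\geq\min_k|c_k|\,\hbar(N_k).
\end{equation}
Displacing $N_1$ from its own mixed space displaces the product from $W\times\R^{m'}$. By Remark \ref{cutoff},
\begin{equation}\label{eq:tilde2}
e(\widetilde N)\leq|c_1|\,e(N_1).
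\end{equation}

We claim that $\widetilde N$ generates $L^s_r$. A point of $\Sigma(\widetilde N)$ is a triple of points of the sets $\Sigma(N_k)$ whose projections form a triangle. The vertices of this triangle satisfy $z_k\in L_k\cup(L_k+v)$. Two of the three vertices are either both translated by $v$ or both untranslated, so their distance is bounded independently of $v$. Since $|z_j-z_k|=|\zeta_j-\zeta_k|\,|y|$, all three sides are bounded independently of $v$. Thus, for $v$ long enough, the triangle belongs either to $\T_r$ or to $\T_r+(v,v,v)$.

In the second case its fourth vertex lies in $z_4(\T_r)+v$, which misses $L^s_r$ for $v$ long enough. By Proposition \ref{onshell}, the part of $\Sigma(\widetilde N)$ over $L_r^s$ therefore consists exactly of the triples over $\T^s_r$. There is one triple over each such triangle, and these triples form an open subset of $\Sigma(\widetilde N)$.

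It remains to check transversality at such a triple. Take any vector of $B$. Each $N_k$ is transversal to its mixed space, so after subtracting a vector tangent to $\prod N_k$ we may assume that the vector lies in $E\times\R^{m'}$. By Proposition \ref{onshell}(1), its $E$-component is the sum of a vector in $W$ and a vector tangent to $\prod L_k$. The latter lifts to a vector tangent to $\prod\Sigma(N_k)$. After subtracting this lift, we are left with a vector in $W\times\R^{m'}$. So the intersection is transversal, and $\pi$ maps it diffeomorphically onto $L_r^s$, because $z_4$ does so for $\T_r^s$. The claim is proved.

By Proposition \ref{onshell}(3), there is a symplectomorphism $\varphi$ of $\C^n$ with $\varphi(L^s_r)=\rho L$. Then $N^*=\rho^{-1}(\varphi\times\mathrm{id})(\widetilde N)$ generates $L$, and \eqref{eq:renorm} follows from \eqref{eq:tilde1} and \eqref{eq:tilde2}.
\end{proof}

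\subsection{Smooth Lagrangian submanifolds}

\begin{proof}[Proof of Theorem \ref{main} for smooth $L$]
Assume that $L$ does not inscribe $Q$. We use Proposition \ref{renorm} with two different sets of choices.

First, label the points so that $|a_4|$ is the smallest of the $|a_k|$, and take $r>1$ close to $1$. Then $|c_k|\geq1$ for all $k$, and $\rho<1$. By \eqref{eq:renorm},
$$
\hbar(N^*)\geq\rho^{-2}\hbar(N),\qquad\rho^{-2}>1 .
$$
Start with $N=L$, which has $\hbar>0$, and iterate. Then apply Corollary \ref{bounded}. We conclude that, for every $t>0$, there is $N_t$ generating $L$ with
\begin{equation}\label{eq:Nt}
\hbar(N_t)>t,\qquad e(N_t)\leq E_0 .
\end{equation}

Next, label the points so that $|a_4|$ is the largest of the $|a_k|$, and take $r<1$ close to $1$. Now $|c_1|\leq1$ and $\rho>1$. So there are constants $\alpha>0$ and $\beta\in(0,1)$, independent of $N$, such that
$$
\hbar(N^*)\geq\alpha\,\hbar(N),\qquad e(N^*)\leq\beta\,e(N).
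$$
Let $\delta$ be given by Theorem \ref{lower}. Choose an integer $j$ with $\beta^jE_0<\delta$, and then $t$ with $\alpha^jt>2\delta$. Apply the second renormalization $j$ times to the manifold $N_t$ of \eqref{eq:Nt}. The result generates $L$ and has $\hbar>2\delta$ and $e<\delta$. This contradicts Theorem \ref{lower}.
\end{proof}

\subsection{Lagrangian submanifolds of class $C^1$}\label{sec:C1}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $L$ be of class $C^1$. Cover it by finitely many pieces which, in affine unitary coordinates, are graphs of $dS$ with $S$ of class $C^2$. In one piece after another, replace $S$ by $S+\chi\cdot(S_\epsilon-S)$. Here $S_\epsilon$ is a mollification of $S$, and the smooth cutoff functions $\chi$ equal $1$ on smaller open pieces that still cover $L$. Each step is $C^1$-small on the submanifold, and it preserves smoothness where smoothness already holds. In this way we obtain smooth closed Lagrangian submanifolds $L_j$ converging to $L$ in the $C^1$ topology.

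Let $(x_j,y_j)$ solve \eqref{eq:peg} for $L_j$. After passing to a subsequence, $(x_j,y_j)\to(x,y)$ and $y_j/|y_j|\to\eta$, with $|\eta|=1$. Clearly $x+\zeta_ky\in L$ for all $k$. Suppose that $y=0$. Then $(\zeta_1-\zeta_2)\eta$ and $(\zeta_1-\zeta_3)\eta$ are limits of rescaled chords of the $L_j$ shrinking to $x$. By the $C^1$ convergence they belong to $T_xL$, which contradicts Lemma \ref{real}. Hence $y\neq0$.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{sec:floer}

We begin by stating the standard facts of Floer theory that we need. They concern only holomorphic curves of area below that of any disc bubble. For this reason they require no monotonicity, no orientations and no virtual techniques. The analysis is that of \cite{Flo}, \cite{Che} and \cite{Oh1}, and is treated in detail in \cite{Oh2}.

Let $N\subset\C^M$ be a closed Lagrangian submanifold, and let $V$ be an affine Lagrangian subspace which meets $N$ transversally in a nonempty set $P$. Fix $t>0$. All almost complex structures will be tamed by $\omega$ and standard outside a compact set. We call $J_0$ \emph{admissible} if $N$ bounds no nonconstant $J_0$-holomorphic disc of area at most $t$. For a generic family $J=(J_s)_{0\leq s\leq1}$ starting at an admissible $J_0$, consider the finite energy solutions of
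\begin{equation}\label{eq:floer}
\partial_\sigma u+J_s\,\partial_su=0,\qquad u:\R\times[0,1]\to\C^M,\quad u(\cdot,0)\subset N,\quad u(\cdot,1)\subset V .
\end{equation}
These strips are regular, and they stay in a compact set by the maximum principle. There are no nonconstant holomorphic spheres, and no nonconstant discs with boundary on $V$. So the spaces of strips of area $\omega(u)<t$ are compact up to breaking.

Let $\mathcal R$ be the ring of finite sums of powers $T^a$, $a\geq0$, with coefficients in $\mathbb Z/2$, modulo $T^t$. Let $\partial$ be the $P\times P$ matrix over $\mathcal R$ with entries
$$
\partial_{qp}=\sum_uT^{\omega(u)} .
$$
The sum is over the nonconstant strips from $p$ to $q$ that are isolated up to translation. All its exponents are positive. The facts we use are the following.

\begin{itemize}
\item[(F1)] $\partial^2=0$.
\item[(F2)] If $J_0$ and $J_0'$ are joined by a path of admissible structures, then the matrices defined by $J$ and $J'$ are conjugate by an invertible matrix over $\mathcal R$.
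\item[(F3)] If $e(N,V)<E<t$, then $T^E\,\mathrm{id}=\partial K+K\partial$ for some matrix $K$ over $\mathcal R$.
\end{itemize}

For the reader's convenience, we recall why the truncation at $T^t$ is harmless. Fact (F1) counts the ends of the one-dimensional moduli spaces of area less than $t$.

In (F2), the conjugating matrix counts the solutions of \eqref{eq:floer} with $J$ depending on $\sigma$. Their energy equals their area, and only constants have area zero. So this matrix is the identity plus terms with positive exponents, and it is invertible.

For (F3), take a Hamiltonian $G_s$ of Hofer length at most $E$ which displaces $N$ from $V$. Insert $X_{G_s}$ in \eqref{eq:floer}, switched on over an interval of $\sigma$ of variable length $R\geq0$, and switched off entirely for $R=0$. The energy of a solution is at most $\omega(u)+E$. We give it the weight $T^{\omega(u)+E}$, so the exponent is nonnegative, and no bubbling occurs when it is less than $t$. For large $R$ there are no solutions with exponent less than $t$, because $G_s$ has no chord from $N$ to $V$. The matrix $K$ counts the isolated solutions. The ends of the one-dimensional families are the broken solutions, which give $\partial K+K\partial$, and the constants at $R=0$, which give $T^E\,\mathrm{id}$.

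\begin{lemma}\label{concave}
Let $N$, $V$ and $P$ be as above, and let $\delta>0$. Let $H$ be a compactly supported smooth function, locally constant near $P$, such that
\begin{enumerate}
\item $|H(p)-H(q)|\geq\delta$ for all distinct $p,q\in P$,
\item $N_\tau=\phi_H^\tau(N)$ meets $V$ exactly in $P$, for every $\tau\in[-1,1]$.
\end{enumerate}
If $\hbar(N)>2\delta$, then $e(N,V)\geq\delta$.
\end{lemma}

\begin{proof}
Fix $t$ with $2\delta<t<\hbar(N)$. By the definition of $\hbar$, some compactly supported Hamiltonian diffeomorphism pulls the standard complex structure back to a structure $I$ which is admissible for $N$. Then $I_\tau=(\phi^\tau_H)_*I$ is admissible for $N_\tau$. The flow of $H$ is the identity near $P$, so $N_\tau$ is transversal to $V$.

Let $\partial^\tau$ be the matrix of $(N_\tau,V)$ for a generic family starting at $I_\tau$. Let $b(\tau)$ be the minimum of $2\delta$ and all the exponents occurring in $\partial^\tau$. By (F2), the number $b(\tau)$ does not depend on the family. It is positive.

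\smallskip\noindent
\emph{The function $b$ is concave on $[-1,1]$.}
Fix $\tau$ and a generic family $J$ starting at $I_\tau$. The support of $X_H$ meets $N_\tau$ and $V$ in disjoint compact sets. So there is a smooth function $\kappa$ such that $\kappa X_H=X_H$ near $N_\tau$ and $\kappa X_H=0$ near $V$. For $\tau'$ near $\tau$ and $0\leq\nu\leq1$, let $\Phi_\nu$ be the flow of the field $((1-\nu)\kappa+\nu)X_H$ at time $\tau'-\tau$.

These diffeomorphisms are compactly supported and $C^1$-close to the identity, so the structures $(\Phi_\nu)_*J_s$ are tame. Each $\Phi_\nu$ agrees with $\phi_H^{\tau'-\tau}$ on $N_\tau$. By Stokes' theorem, it preserves the areas of the discs with boundary on $N_\tau$. Hence $(\Phi_\nu)_*I_\tau$ is a path of admissible structures for $N_{\tau'}$, ending at $I_{\tau'}$. By (F2), we may compute $b(\tau')$ with the family $(\Phi_0)_*J$.

The map $\Phi_0$ fixes $V$ pointwise. So $u\mapsto\Phi_0\circ u$ is a bijection from the strips of $(N_\tau,V,J)$ to those of $(N_{\tau'},V,(\Phi_0)_*J)$, and it preserves regularity and index. By Stokes' theorem again, it changes the area of every strip from $p$ to $q$ by
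$$
\varepsilon\,(\tau'-\tau)\,(H(q)-H(p)),
$$
where $\varepsilon=\pm1$ is fixed by the orientation conventions. Let $b_{qp}$ be the least exponent of $\partial^\tau_{qp}$, when this entry is nonzero. Take $\tau'$ so close to $\tau$ that all these changes are smaller than $t-2\delta$ in absolute value. Then
\begin{equation}\label{eq:b}
b(\tau')=\min\Big\{2\delta,\ \min_{\partial^\tau_{qp}\neq0}\big[\,b_{qp}+\varepsilon(\tau'-\tau)(H(q)-H(p))\,\big]\Big\}.
\end{equation}
Thus $b$ is locally a minimum of finitely many affine functions, and so it is concave.

\smallskip\noindent
\emph{Conclusion.}
Suppose that $e(N,V)<E<\delta$. In the identity (F3), the left side is nonzero with exponent $E$. So $\partial^0$ has an exponent at most $E$, and $b(0)<\delta$.

Write $\partial^0=T^{b(0)}D+(\text{terms with larger exponents})$, where $D$ is a nonzero matrix over $\mathbb Z/2$. Since $2b(0)<t$, fact (F1) gives $D^2=0$. Therefore $D$ is not diagonal, and $b_{qp}=b(0)$ for some $p\neq q$.

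By \eqref{eq:b} and hypothesis (1), there is a number $\gamma$ with $|\gamma|\geq\delta$ such that $b(\tau)\leq b(0)+\gamma\tau$ for $\tau$ near $0$. By concavity, this inequality holds on all of $[-1,1]$. At one of the endpoints it gives $b\leq b(0)-\delta<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We first choose $\delta$, using only $L$. Let $\Pi_0$ be a Lagrangian subspace of $\C^n$ transversal to some tangent space of $L$. The image of $L$ in $\C^n/\Pi_0$ has nonempty interior. By Sard's theorem, some translate $\Pi$ of $\Pi_0$ meets $L$ transversally in a nonempty finite set $P_0$.

Take a compactly supported smooth function $h$ on $\C^n$ which is locally constant near $P_0$ and injective on $P_0$. Its flow fixes a neighborhood of $P_0$, and the part of $L$ outside this neighborhood is at a positive distance from $\Pi$. So, after multiplying $h$ by a small positive constant, we have
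\begin{equation}\label{eq:h}
\phi_h^\tau(L)\cap\Pi=P_0,\qquad|\tau|\leq1 .
\end{equation}
Choose $\delta>0$ such that $|h(p)-h(q)|\geq\delta$ for all distinct $p,q\in P_0$. Choose also $v$ such that $L+v$ misses $L$, $\Pi$ and the support of $h$.

Now suppose that $N$ generates $L$ and that $\hbar(N)>2\delta$. By Proposition \ref{cut}, there is $N'$, in some big phase space $\C^n\times\C^m$, which generates $L$ with residue $L+v$ and satisfies
$$
\hbar(N')>2\delta,\qquad e(N')\leq e(N).
$$
Put $V=\Pi\times\R^m$. By Definition \ref{gen}, $N'$ meets $V$ transversally, in a set $P$ which $\pi$ maps bijectively onto $P_0$.

Let $H$ be the pull-back of $h$ to the big phase space, cut off outside a ball containing the trajectories of $N'$ in its interior. Then $\phi_H^\tau(N')$ generates $\phi_h^\tau(L)$, with residue $L+v$. By \eqref{eq:h}, it meets $V$ exactly in $P$ for $|\tau|\leq1$. So Lemma \ref{concave} applies. Since $V$ is contained in the mixed space,
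$$
e(N)\geq e(N')\geq e(N',V)\geq\delta . \qedhere
$$
\end{proof}

\end{document}
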